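\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Associated spaces with small complements]{Associated spaces with small complements for Schauder frames, and superreflexive spaces with bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Banach spaces; Schauder frames; Szlenk index; Superreflexivity}
\subjclass[2020]{Primary 46B15, Secondary 46B03, 46B28}

\begin{document}

\begin{abstract}
We prove that every shrinking Schauder frame for a Banach space $X$
dilates to a shrinking basis of $X\oplus Y$, where $Y$ is complemented
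in an $\ell_p$-sum of finite dimensional spaces and $1<p<\infty$ is
arbitrary. In particular, the dilation need not raise the Szlenk index.
We also prove that every boundedly complete Schauder frame dilates to a
boundedly complete basis. If blocks of a shrinking frame may be repeated,
then the associated space can be found inside $\ell_p(X)$. As an
application, every separable superreflexive space embeds into a
superreflexive space with a basis, and it does so complementably if it
has the approximation property.
\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

A frame for a Hilbert space, in the sense of Duffin and Schaeffer
\cite{DS}, is a coordinate system which is allowed to be redundant.
Han and Larson \cite{HL} showed that the redundancy can always be removed
by enlarging the space: each frame for $H$ is the orthogonal projection
of a Riesz basis of a Hilbert space $H\oplus H'$. Thus nothing of the
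geometry of $H$ is lost in passing from a frame to a basis. This paper
concerns how much must be lost when the same is done in a Banach space.

Throughout, $X$ is a real, separable, infinite dimensional Banach space.
The following notions come from \cite{CHL}, \cite{CDOSZ}, \cite{CL} and
\cite{L}.

\begin{defn}
A {\em Schauder frame} for $X$ is a sequence
$(x_i,f_i)_{i=1}^\infty$ in $X\times X^*$ for which the operators
$A_nx=\sum_{i=1}^n f_i(x)x_i$ converge pointwise to the identity.
It is {\em shrinking} if $\|x^*-x^*A_n\|\to0$ for every $x^*\in X^*$,
and {\em boundedly complete} if $\sum x^{**}(f_i)x_i$ is norm convergent
for every $x^{**}\in X^{**}$.

A basis $(z_i)_{i=1}^\infty$ of a Banach space $Z$ is an
{\em associated basis} for the frame, and $Z$ is an
{\em associated space}, if the formulas
\[
Tx=\sum f_i(x)z_i\qquad\text{and}\qquad
S\Big(\sum a_iz_i\Big)=\sum a_ix_i
\]
define bounded operators $T:X\to Z$ and $S:Z\to X$.
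\end{defn}

Since $ST=\Id_X$, an associated space is isomorphic to $X\oplus\ker S$,
and $\ker S$ takes the place of $H'$. Associated spaces always exist
\cite{CDOSZ}. The basic result on choosing them well is due to Beanland,
Freeman and Liu.

\begin{thm}[\cite{BFL}]\label{T:BFL}
A Schauder frame has a shrinking associated basis exactly when it is
shrinking. It has a reflexive associated space exactly when it is both
shrinking and boundedly complete.
\end{thm}

Their proof uses tree estimates, and it also bounds the Szlenk index: if
$\Sz(X)\le\omega^{\alpha\omega}$, then $Z$ can be chosen with
$\Sz(Z)\le\omega^{\alpha\omega}$. For $X=\ell_2$, whose index is $\omega$,
the resulting bound is $\omega^\omega$. Beanland and Freeman \cite{BF}
later gave an explicit norm for a shrinking associated basis. For that
norm $\ker S$ is $c_0$-saturated, so their space is not reflexive when
$\ker S$ is infinite dimensional. For frames which are only boundedly
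complete, boundedly complete associated bases were obtained under extra
hypotheses in \cite{L}. Freeman, Hu, Liu and Shen \cite{FHLS} recently
constructed boundedly complete dilations of operator-valued measures, a
setting which for frames corresponds to unconditional convergence.

We show that $\ker S$ can be taken complemented in one classical space
which depends on neither $X$ nor the frame, and we settle the boundedly
complete case in general. For $1<p\le\infty$, write $(\sum F_k)_p$ for
the $\ell_p$-sum of spaces $F_k$, with the $c_0$-sum understood when
$p=\infty$. Johnson's space $C_p$ \cite{J} is such a sum, taken over a
sequence which is Banach--Mazur dense in the finite dimensional spaces
and in which each term occurs infinitely often. It contains a
complemented isomorphic copy of $(\sum F_k)_p$ whenever all $F_k$ are
finite dimensional.

\begin{thm}\label{T:main}
Let $(x_i,f_i)_{i=1}^\infty$ be a Schauder frame for $X$ and let
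$1<p\le\infty$.
\begin{enumerate}
\item[(a)] The frame is shrinking if and only if it has a shrinking
associated basis for which $\ker S$ is isomorphic to a complemented
subspace of $C_p$.
\item[(b)] The frame is boundedly complete if and only if it has a
boundedly complete associated basis.
\end{enumerate}
\end{thm}

The idea of adding $C_p$ to a space with a suitable approximation
property, in order to obtain a finite dimensional decomposition (FDD) or
a basis, goes back to Johnson and to Lusky; see \cite{J}, \cite{Lu} and
the survey \cite{C}. In Theorem \ref{T:main} the basis has in addition to
project term by term onto a prescribed frame. Our proof uses neither
Theorem \ref{T:BFL} nor tree estimates. Taking $p=2$ recovers
Theorem \ref{T:BFL} with the least possible Szlenk indices.

\begin{cor}\label{C:Szlenk}
Every shrinking Schauder frame for $X$ has a shrinking associated basis
whose closed span $Z$ satisfies $\Sz(Z)=\Sz(X)$ and
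$Z^{**}/Z\cong X^{**}/X$. If the frame is also boundedly complete, then
the same space $Z$ is reflexive and $\Sz(Z^*)=\Sz(X^*)$.
\end{cor}

This is an analogue for frames of Schlumprecht's theorem \cite{S} that a
space with separable dual embeds into a space with a shrinking basis and
the same Szlenk index.

Although $C_p$ is asymptotically small, every Banach space is finitely
representable in it. Some loss of local structure is unavoidable, as
there is a shrinking and boundedly complete frame for $\ell_2$ with no
superreflexive associated space (Proposition \ref{P:example}). The loss
disappears if we allow the operation which Pe\l czy\'nski \cite{P} used
to show that separable spaces with the bounded approximation property are
complemented in spaces with bases.

\begin{defn}\label{D:rep}
Let $I_1<I_2<\cdots$ be finite intervals which partition $\N$ and let
$(M_k)_{k=1}^\infty\subset\N$. For $k=1,2,\dots$ in turn, list the block
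$(x_i,f_i/M_k)_{i\in I_k}$ a total of $M_k$ times in succession. We call
the resulting sequence a {\em repetition} of $(x_i,f_i)_{i=1}^\infty$.
\end{defn}

\begin{thm}\label{T:rep}
Let $1<p<\infty$. Every shrinking Schauder frame for $X$ has a repetition
which is a Schauder frame with a shrinking associated basis whose closed
span is isomorphic to a subspace of $\ell_p(X)$.
\end{thm}

For $p=2$ this associated space has every type and cotype that $X$ has,
and it is superreflexive or UMD if $X$ is. If $X$ embeds into $L_p$ or
$\ell_p$, then so does the space obtained for that $p$. Theorem
\ref{T:rep} leads to superreflexive versions of the theorem of
Pe\l czy\'nski \cite{P} and Johnson, Rosenthal and Zippin \cite{JRZ}, and
of Zippin's embedding theorem \cite{Z}.

\begin{thm}\label{T:super}
Let $X$ be separable and superreflexive.
\begin{enumerate}
\item[(a)] $X$ has the approximation property if and only if it has a
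Schauder frame with a superreflexive associated space. In that case $X$
is isomorphic to a complemented subspace of a superreflexive space with a
basis.
\item[(b)] In all cases, $X$ is isomorphic to a subspace of a
superreflexive space with a basis.
\end{enumerate}
\end{thm}

The closest earlier results that we know of are the following. Odell and
Schlumprecht \cite{OS2} embedded each separable superreflexive space into
a reflexive space whose FDD satisfies nontrivial upper and lower
estimates; we use their theorem for (b). Johnson and Zheng \cite{JZh}
embedded separable uniformly convex spaces with the unconditional tree
property into uniformly convex spaces with unconditional FDDs. We do not
characterize which individual frames have a superreflexive associated
space.

A Schauder frame together with an associated space is an atomic
decomposition with respect to the corresponding sequence space, so our
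results may also be read as statements about replacing the sequence space
of an atomic decomposition. Theorem \ref{T:main} and Corollary
\ref{C:Szlenk} are proved in Section \ref{S:2}, and Theorems \ref{T:rep}
and \ref{T:super} in Section \ref{S:3}.

\section{Shrinking and boundedly complete associated bases}\label{S:2}

The letter $J$ always denotes a finite interval in $\N$. Given a Schauder
frame, we put $A_Jx=\sum_{i\in J}f_i(x)x_i$ and $C=\sup_J\|A_J\|$. Then
$1\le C<\infty$ by the uniform boundedness principle.

In constructing associated bases we may and do assume that $x_i\neq0$ for
all $i$. Indeed, let $N=\{i:x_i=0\}$, and suppose that
$(z_i)_{i\notin N}$ is an associated basis, with closed span $Z$, for the
remaining pairs. For $i\in N$ let $z_i$ be $2^{-i}(1+\|f_i\|)^{-1}$ times
the $i$th unit vector of $\ell_p(N)$. Here we use $c_0(N)$ if $p=\infty$,
and we use $p=2$ for Theorem \ref{T:main}(b). Then $(z_i)_{i=1}^\infty$
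is a basis of $Z\oplus\ell_p(N)$ associated to the whole frame, and
$\ker S$ has gained the summand $\ell_p(N)$. This affects none of our
conclusions. For Theorem \ref{T:rep}, one puts the omitted indices back
into the intervals $I_k$ and applies this remark to the repetition.

Our first step is to block a shrinking frame so that only neighboring
blocks interact significantly. This is in the spirit of the blocking
technique of Johnson and Zippin \cite{JZ}. The device of giving a large
weight to the early frame coefficients is taken from \cite{BFL} and
\cite{BF}.

\begin{lem}\label{L:block}
Let $(x_i,f_i)_{i=1}^\infty$ be a shrinking Schauder frame for $X$. There
are integers $0=n_0<n_1<\cdots$ and finite rank operators
$U_k:X\to\ell_2$ such that, if $I_k=(n_{k-1},n_k]$,
\[
\|x\|_k=\big(\|x\|^2+\|U_kx\|^2\big)^{1/2}\qquad\text{and}\qquad
\rho_k(x)=\max_{J\subseteq I_k}\|A_Jx\|_k,
\]
then the following hold.
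\begin{enumerate}
\item[(a)] $\rho_k(x)\le(C+1)\|x\|$ for all $k\in\N$ and $x\in X$.
\item[(b)] $\rho_j(x)\le2^{-\max(j,k)}\|x\|_k$ whenever $|j-k|\ge2$ and
$x\in\spn(x_i)_{i\in I_k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $n_1=1$ and $U_1=U_2=0$. Let $k\ge3$ and suppose that
$n_1,\dots,n_{k-2}$ and $U_1,\dots,U_{k-1}$ have been chosen. For
$j\le k-2$ the seminorm $\rho_j$ is already defined, and
$\rho_j(x)\le\sum_{i\in I_j}|f_i(x)|\,\|x_i\|_j$. Hence, for $\lambda$
large enough, $U_kx=\lambda(f_1(x),\dots,f_{n_{k-2}}(x),0,0,\dots)$
satisfies
\begin{equation}\label{E:past}
\rho_j(x)\le2^{-k}\|U_kx\|\qquad\text{for all }j\le k-2\text{ and }x\in X.
\end{equation}
As $\min J\to\infty$, we have $A_Jx\to0$ for each $x$. We also have
$\|f_iA_J\|\to0$ for each $i$, because the frame is shrinking. So we may
choose $n_{k-1}>n_{k-2}$ such that whenever $\min J>n_{k-1}$,
\begin{equation}\label{E:future}
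\|U_kA_J\|\le1,\quad\text{and}\quad
\|A_Jx\|_k\le2^{-k}\|x\|\ \text{ for all }x\in\spn(x_i)_{i\le n_{k-2}}.
\end{equation}
This completes the induction. The first inequality in \eqref{E:future}
gives (a). For $j\le k-2$, (b) follows from \eqref{E:past}. For
$j\ge k+2$, it follows from the second inequality in \eqref{E:future}
with $j$ in place of $k$.
\end{proof}

The next proposition assembles an associated basis from norms given on
the individual blocks. As in the Hilbert space case, the complement of
$X$ will be the kernel of the Gram matrix $(f_j(x_i))$. The point is that
this matrix can act boundedly on an $\ell_p$-sum even when the sequences
$(f_i(x))_{i=1}^\infty$ do not all belong to that sum.

Let $0=n_0<n_1<\cdots$ and $I_k=(n_{k-1},n_k]$. Let $(e_i)$ be the unit
vectors of $c_{00}$ and let $F_k=\spn(e_i)_{i\in I_k}$. Define
$S_k:F_k\to X$ and $T_k:X\to F_k$ by
\[
S_k\Big(\sum_{i\in I_k}a_ie_i\Big)=\sum_{i\in I_k}a_ix_i
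\qquad\text{and}\qquad T_kx=\sum_{i\in I_k}f_i(x)e_i .
\]
Note that $x=\sum_kS_kT_kx$ for all $x\in X$.

\begin{prop}\label{P:glue}
Let $(x_i,f_i)_{i=1}^\infty$ be a Schauder frame for $X$. Suppose that
the spaces $F_k$ carry norms such that, for some $K\ge1$,
\begin{enumerate}
\item[(i)] $\|S_k\|$, $\|T_k\|$ and the basis constant of
$(e_i)_{i\in I_k}$ are at most $K$ for all $k$,
\item[(ii)] $\|T_jS_k\|\le K2^{-\max(j,k)}$ whenever $|j-k|\ge2$.
\end{enumerate}
Let $1<p\le\infty$ and $W=(\sum F_k)_p$. Then there is a complemented
subspace $Y$ of $W$ such that $X\oplus Y$ is an associated space for the
frame, with $Tx=(x,0)$ and $S(x,y)=x$. If the frame is shrinking, then so
is the associated basis.
\end{prop}

\begin{proof}
Define $G$ on $W$ by $(Gw)_j=\sum_kT_jS_kw_k$. Each of the three central
diagonals of this operator matrix has norm at most $K^2$, and the norms
of the other entries are summable by (ii). Thus $G:W\to W$ is bounded. We
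have $Ge_i=(T_jx_i)_{j=1}^\infty$, and hence
$(G^2e_i)_j=\sum_kT_jS_kT_kx_i=T_jx_i$. So $G$ is a projection. Let
$Y=\ker G$ and $Z=X\oplus_\infty Y$, and define
\[
z_i=\big(x_i,(\Id-G)e_i\big)\in Z,\qquad z_i^*(x,y)=f_i(x)+e_i^*(y),
\]
where $(e_i^*)$ are the coordinate functionals on $W$. As
$e_j^*(Ge_i)=f_j(x_i)$, we have $z_j^*(z_i)=\delta_{ij}$. Put
$P_nz=\sum_{i\le n}z_i^*(z)z_i$. To show that $(z_i)$ is a basis, it
suffices to show that $P_nz\to z$ for each $z\in Z$.

Let $\Delta_m=\{(j,k):\min(j,k)\le m<\max(j,k)\}$. For bounded
nonnegative sequences $\alpha$ and $\beta$, (i) and (ii) give
\begin{equation}\label{E:cut}
\begin{split}
\sum_{(j,k)\in\Delta_m}\alpha_j\|T_jS_k\|\beta_k
&\le K^2(\alpha_m\beta_{m+1}+\alpha_{m+1}\beta_m)\\
&\qquad+2K\|\alpha\|_\infty\|\beta\|_\infty\sum_{l>m}l2^{-l}.
\end{split}
\end{equation}
This tends to $0$ as $m\to\infty$ if either $\alpha$ or $\beta$ is a null
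sequence.

Fix $z=(x,y)\in Z$ with $y=(y_k)$, and let $R_m$ be the projection of $W$
onto its first $m$ summands. Since $y=(\Id-G)y$, we have
\begin{equation}\label{E:tail}
z-P_{n_m}z=\big(x-A_{n_m}x-u_m,\ (\Id-G)(\Id-R_m)y-v_m\big),
\end{equation}
where $u_m=\sum_{k\le m}S_ky_k$ and $v_m=(\Id-G)\sum_{k\le m}T_kx$. We
claim that
\begin{equation}\label{E:uv}
\begin{split}
u_m&=\sum_{(j,k)\in\Delta_m}\sgn(j-k)\,S_jT_jS_ky_k,\\
v_m&=\sum_{(j,k)\in\Delta_m}\sgn(k-j)\,T_jS_kT_kx .
\end{split}
\end{equation}
For the first formula, write $u_m=\sum_jS_jT_ju_m$. We have
$T_ju_m=\sum_{k\le m}T_jS_ky_k$, and this equals $-\sum_{k>m}T_jS_ky_k$
because $Gy=0$. Use the former expression for $j>m$ and the latter for
$j\le m$. For the second formula, the $j$th component of $v_m$ is
$-\sum_{k\le m}T_jS_kT_kx$ if $j>m$, while for $j\le m$ it is
\[
T_jx-\sum_{k\le m}T_jS_kT_kx=\sum_{k>m}T_jS_kT_kx .
\]
This proves \eqref{E:uv}.

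We have $\|y_k\|\to0$. Also $\|T_kx\|\to0$: this holds for each $x_i$ by
(ii), the $x_i$ span a dense subspace, and $\|T_k\|\le K$. By
\eqref{E:cut} and \eqref{E:uv}, $u_m\to0$ and $v_m\to0$. Thus
$P_{n_m}z\to z$ by \eqref{E:tail}. If $n_m<n\le n_{m+1}$, then
$P_nz-P_{n_m}z=(S_{m+1}b,(\Id-G)b)$, where $b$ is an initial segment of
$T_{m+1}x+y_{m+1}$. By (i),
$\|b\|\le K(\|T_{m+1}x\|+\|y_{m+1}\|)$, which tends to $0$. Hence
$P_nz\to z$, and $(z_i)$ is a basis for $Z$. The expansion of $(x,0)$ is
$\sum f_i(x)z_i$, and the first coordinate projection maps $z_i$ to
$x_i$. So $(z_i)$ is an associated basis with the stated operators $T$
and $S$.

Now assume that the frame is shrinking. Each $z^*\in Z^*$ has the form
$z^*(x,y)=x^*(x)+w^*(y)$ with $x^*\in X^*$ and $w^*=(w_j^*)\in W^*$. Put
$\alpha_j=\|x^*S_j\|+\|w_j^*\|$. As $p>1$, we have $\|w_j^*\|\to0$. By
(ii), $\|f_iS_j\|\to0$ as $j\to\infty$ for each $i$. The $f_i$ span a
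dense subspace of $X^*$, and so $\|x^*S_j\|\to0$. Thus $\alpha$ is a null
sequence. Taking the supremum over $z\in B_Z$ in \eqref{E:tail} and using
\eqref{E:uv}, we get
\begin{align*}
\|z^*-z^*P_{n_m}\|&\le\|x^*-x^*A_{n_m}\|+\|w^*(\Id-G)(\Id-R_m)\|\\
&\qquad+K\sum_{(j,k)\in\Delta_m}\alpha_j\|T_jS_k\| .
\end{align*}
The first term tends to $0$ because the frame is shrinking, the second
because $p>1$, and the third by \eqref{E:cut}. Hence $(z_i^*)$ spans a
dense subspace of $Z^*$, and $(z_i)$ is shrinking.
\end{proof}

A boundedly complete frame requires a different method. We use the
interpolation scheme of Davis, Figiel, Johnson and Pe\l czy\'nski
\cite{DFJP}, which was applied to dilations in \cite{FHLS}. The set which
we interpolate need not be weakly compact, but coordinatewise compactness
will be enough.

\begin{prop}\label{P:bc}
Every boundedly complete Schauder frame has a boundedly complete
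associated basis.
\end{prop}

\begin{proof}
Let $Z_0$ be the minimal associated space of \cite{CDOSZ}. It is the
Banach space of all $a\in\R^\N$ for which $\sum a_ix_i$ converges, with
norm $\|a\|_0=\sup_J\|\sum_{i\in J}a_ix_i\|$, and $(e_i)$ is a bimonotone
basis for it. Write $P_J$ and $P_n=P_{[1,n]}$ for the coordinate
projections on $\R^\N$, and give $\R^\N$ the product topology. Let
\begin{align*}
L_0&=\big\{(x^{**}(f_i))_{i=1}^\infty:x^{**}\in B_{X^{**}}\big\},\\
L&=L_0\cup\bigcup_{n\in\N}P_nL_0\cup\{\pm e_i/\|x_i\|:i\in\N\}.
\end{align*}
The frame is boundedly complete and
$\sum_{i\in J}x^{**}(f_i)x_i=A_J^{**}x^{**}$, so $L\subseteq CB_{Z_0}$.
The set $L_0$ is compact in $\R^\N$, since $B_{X^{**}}$ is $w^*$-compact.
The set $L_0\cup\bigcup_nP_nL_0$ is a continuous image of
$(\N\cup\{\infty\})\times L_0$, and $\pm e_i/\|x_i\|\to0$ coordinatewise.
Thus $L$ is compact. Let $D$ be its closed convex hull in $\R^\N$. Then
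$D$ is compact, convex and symmetric, and $P_nD\subseteq D$ for all $n$.

We claim that $D\subseteq CB_{Z_0}$. Each $a\in D$ is the barycenter of a
Borel probability measure $\mu$ on $L$. Therefore $\|P_Ja\|_0\le C$ for
all $J$, and if $\min J>m$ then
\[
\|P_Ja\|_0\le\int_L\|P_Jb\|_0\,d\mu(b)\le\int_L\|b-P_mb\|_0\,d\mu(b).
\]
The last integrand is lower semicontinuous, is bounded by $C$, and tends
to $0$ at every point of $L$ as $m\to\infty$. By dominated convergence,
$\sum a_ix_i$ is Cauchy. The claim follows.

For $k\in\N$ let $|\cdot|_k$ be the gauge of $2^kD+2^{-k}B_{Z_0}$. It is
an equivalent norm on $Z_0$ for which each $P_n$ is a contraction. Let
$Z$ be the Banach space of all $a\in Z_0$ with
\[
\|a\|_Z=\Big(\sum_{k=1}^\infty|a|_k^2\Big)^{1/2}<\infty .
\]
Then $D\subseteq B_Z$, so each $e_i$ belongs to $Z$. For $a\in Z$ and
$k\in\N$ we have $|a-P_na|_k\le2|a|_k$ and $\lim_n|a-P_na|_k=0$. Hence
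$(e_i)$ is a basis for $Z$. It is an associated basis, because
$T(B_X)\subseteq L_0\subseteq B_Z$ and the inclusion $Z\to Z_0$ is
bounded.

Finally, let $a\in\R^\N$ satisfy $\sup_n\|P_na\|_Z<1$, and fix $k$. For
each $n$ there is $d_n\in D$ with $\|P_na-2^kd_n\|_0\le2^{-k}$. Some
subsequence of $(d_n)$ converges coordinatewise to an element $d\in D$,
and then $\|P_J(a-2^kd)\|_0\le2^{-k}$ for all $J$. As $d\in Z_0$, it
follows that $\limsup_{\min J\to\infty}\|P_Ja\|_0\le2^{-k}$. Since $k$
was arbitrary, $a\in Z_0$. Now $|a|_k=\lim_n|P_na|_k$ for every $k$, and
Fatou's lemma gives $a\in Z$. Thus $(e_i)$ is boundedly complete in $Z$.
\end{proof}

We can now prove the first two results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{T:main}]
(a) Let the frame be shrinking. Apply Lemma \ref{L:block}, and norm $F_k$
by
\[
\|a\|=\max_{J\subseteq I_k}\Big\|\sum_{i\in J}a_ix_i\Big\|_k .
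\]
Then $(e_i)_{i\in I_k}$ is bimonotone, $\|S_ka\|\le\|S_ka\|_k\le\|a\|$,
and $\|T_kx\|=\rho_k(x)$. By the lemma, the hypotheses of Proposition
\ref{P:glue} hold with $K=C+1$. We obtain a shrinking associated basis
for which $\ker S$ is complemented in $(\sum F_k)_p$, and hence is
isomorphic to a complemented subspace of $C_p$. Conversely, if $(P_n)$
are the projections of a shrinking associated basis, then
$x^*-x^*A_n=x^*S(\Id-P_n)T\to0$ in norm for all $x^*\in X^*$.

(b) One implication is Proposition \ref{P:bc}. For the other, let $(z_i)$
be a boundedly complete associated basis and let $x^{**}\in X^{**}$. The
sums $\sum_{i\le n}x^{**}(f_i)z_i=(P_nT)^{**}x^{**}$ are bounded, so they
converge. Applying $S$ shows that $\sum x^{**}(f_i)x_i$ converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Szlenk}]
We use the following standard facts (see \cite{Br}). The Szlenk index is
an isomorphic invariant which does not increase on passing to subspaces.
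It is at least $\omega$ for infinite dimensional spaces, and at most
$\omega$ for $\ell_2$-sums of finite dimensional spaces. Finally,
$\Sz(E\oplus F)=\max(\Sz(E),\Sz(F))$.

Apply Theorem \ref{T:main}(a) with $p=2$. Then $Z\cong X\oplus Y$, where
$Y$ and $Y^*$ embed into $\ell_2$-sums of finite dimensional spaces. Thus
$Y$ is reflexive, $Z^{**}/Z\cong X^{**}/X$, and $\Sz(Z)=\Sz(X)$. Suppose
that the frame is also boundedly complete. Then $X$ is reflexive
\cite{CL}: given $x^{**}\in X^{**}$, the vector $x=\sum x^{**}(f_i)x_i$
satisfies $x^*(x)=\lim_nx^{**}(x^*A_n)=x^{**}(x^*)$ for all $x^*$. Hence
$Z$ is reflexive and $\Sz(Z^*)=\Sz(X^*\oplus Y^*)=\Sz(X^*)$.
\end{proof}

\section{Superreflexive associated spaces}\label{S:3}

We first show that $\ker S$ cannot in general be made superreflexive in
Theorem \ref{T:main}(a), and that the repetition in Theorem \ref{T:rep}
cannot be omitted.

\begin{prop}\label{P:example}
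There is a shrinking and boundedly complete Schauder frame for $\ell_2$
which has no superreflexive associated space.
\end{prop}

\begin{proof}
Let $(u_n)$ be an orthonormal basis. For $n=1,2,\dots$ in turn, list the
$2n+1$ pairs $(u_n,(-1)^ru_n^*)$, $0\le r\le2n$. Each partial sum
operator within the $n$th block is the orthogonal projection onto
$\spn(u_i)_{i\le n}$ or onto $\spn(u_i)_{i<n}$. So this is a shrinking
and boundedly complete frame. Suppose that $(z_i)$ is an associated basis
of a superreflexive space. By the theorem of Gurarii--Gurarii and James
\cite{GG,Ja}, there are $c>0$ and $q<\infty$ with
$\|\sum a_iz_i\|\ge c(\sum\|a_iz_i\|^q)^{1/q}$ for all $(a_i)\in c_{00}$.
As $\|Sz_i\|=1$ for all $i$, we get
$\|T\|\ge\|Tu_n\|\ge c(2n+1)^{1/q}/\|S\|$ for all $n$, which is absurd.
\end{proof}

To prove Theorem \ref{T:rep} we need a norm on each repeated block which
is Euclidean on every single copy of the block, so that the basis
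constant is controlled, but which is comparable to the norm from $X$ on
vectors spread evenly over all copies. Babenko's conditional basis of
Hilbert space makes this possible.

\begin{lem}\label{L:Babenko}
For $1<p<\infty$ there is a normalized basic sequence
$(h_r)_{r=1}^\infty$ in a Hilbert space such that
$M^{-1/p}\|\sum_{r=1}^Mh_r\|\to0$ as $M\to\infty$.
\end{lem}

\begin{proof}
Choose $0<\theta<1$ with $(1-\theta)/2<1/p$. By Babenko's theorem
\cite{Ba}, the trigonometric system in its natural order is a basis of
$L_2([-\pi,\pi],|t|^\theta dt)$. Regard this as a real Hilbert space, and
let $h_r$ be the normalization of $e^{\mathrm{i}rt}$. The normalizing
factor does not depend on $r$, and
\[
\int_{-\pi}^\pi\Big|\sum_{r=1}^Me^{\mathrm{i}rt}\Big|^2|t|^\theta\,dt
\le\int_{-\pi}^\pi\min(M,\pi/|t|)^2|t|^\theta\,dt=O(M^{1-\theta}).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rep}]
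Let $n_k$, $I_k$, $\|\cdot\|_k$ and $\rho_k$ be given by Lemma
\ref{L:block}, and let $F_k$, $S_k$ and $T_k$ be the vector spaces and
linear maps defined before Proposition \ref{P:glue}. Let $(h_r)$ be given
by Lemma \ref{L:Babenko}, with basis constant $B$.

For any choice of $(M_k)$, a partial sum operator of the repetition which
ends among the copies of the $k$th block has the form
\[
\Big(1-\frac{r+1}{M_k}\Big)A_{n_{k-1}}+\frac{r}{M_k}A_{n_k}+\frac1{M_k}A_n
\qquad(0\le r<M_k,\ n\in I_k).
\]
As this is a convex combination, the repetition is a shrinking Schauder
frame.

Fix $k$. Choose $\lambda>0$ so that the Euclidean norm
$|b|=\lambda(\sum_{i\in I_k}b_i^2)^{1/2}$ on $F_k$ satisfies
$\|S_kb\|_k\le|b|$ for all $b$. Since $x_i\ne0$ and
$|f_i(x)|\,\|x_i\|\le\rho_k(x)$ for $i\in I_k$, there is $\gamma>0$ with
$|T_kx|\le\gamma\rho_k(x)$ for all $x\in X$. Choose $M=M_k$ so that
\begin{equation}\label{E:M}
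\gamma\Big\|\sum_{r=1}^Mh_r\Big\|\le M^{1/p}.
\end{equation}
We treat the $M$ copies of $I_k$ as one block of the repetition. Its
coefficient space $\tilde F_k$ consists of the tuples
$a=(a_1,\dots,a_M)$ with $a_r=(a_{r,i})_{i\in I_k}\in F_k$, and its block
operators are
\[
\tilde S_ka=\sum_{r=1}^MS_ka_r\qquad\text{and}\qquad
\tilde T_kx=\frac1M(T_kx,\dots,T_kx).
\]
Define a Hilbert norm $H$ and a norm $\|\cdot\|$ on $\tilde F_k$ by
\begin{align*}
H(a)&=\lambda\Big(\sum_{i\in I_k}\Big\|\sum_{r=1}^Ma_{r,i}h_r\Big\|^2\Big)^{1/2},\\
\|a\|&=M^{1-1/p}\max\Big\{\Big(\sum_{r=1}^M\|S_ka_r\|_k^p\Big)^{1/p},\ H(a)\Big\}.
\end{align*}

We check the hypotheses of Proposition \ref{P:glue}. H\"older's
inequality gives $\|\tilde S_ka\|_k\le\|a\|$. By \eqref{E:M},
\[
\|\tilde T_kx\|=\max\Big\{\|A_{I_k}x\|_k,\
M^{-1/p}\Big\|\sum_{r=1}^Mh_r\Big\|\,|T_kx|\Big\}\le\rho_k(x).
\]
Lemma \ref{L:block} now shows that $\|\tilde S_k\|\le1$,
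$\|\tilde T_k\|\le C+1$, and
$\|\tilde T_j\tilde S_k\|\le2^{-\max(j,k)}$ for $|j-k|\ge2$. An initial
segment of $a\in\tilde F_k$ has the form $a'+a''$, where
\[
a'=(a_1,\dots,a_{s-1},0,\dots,0),\qquad a''=(0,\dots,0,b,0,\dots,0),
\]
and $b$, in the $s$th place, is an initial segment of $a_s$. We have
$H(a')\le BH(a)$, and so $\|a'\|\le B\|a\|$. Since $(h_r)$ is normalized,
$H(a'')=|b|\ge\|S_kb\|_k$ and $|a_s|\le2BH(a)$. Therefore
\[
\|a''\|=M^{1-1/p}|b|\le M^{1-1/p}|a_s|\le2B\|a\|.
\]
So the unit vectors of $\tilde F_k$ have basis constant at most $3B$.

By Proposition \ref{P:glue}, the repetition has a shrinking associated
basis whose closed span is a subspace of $X\oplus(\sum\tilde F_k)_p$. By
its definition, $\tilde F_k$ is isometric to a subspace of
$\ell_p^{M}(X\oplus_2\ell_2^d)\oplus_\infty\ell_2^N$ for some
$d,N\in\N$. Dvoretzky's theorem gives $2$-isomorphic copies of $\ell_2^d$
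and $\ell_2^N$ in $X$. Thus $\tilde F_k$ embeds into $\ell_p^{2M+1}(X)$
with distortion bounded independently of $k$, and
$X\oplus(\sum\tilde F_k)_p$ embeds into $\ell_p(X)$.
\end{proof}

A space without the approximation property has no Schauder frame. In
order to apply Theorem \ref{T:rep} to such a space, we first enlarge it.
Recall that superreflexivity passes to subspaces and quotients, and from
$X$ to $\ell_q(X)$ for $1<q<\infty$. We need the following part of a
theorem of Odell and Schlumprecht.

\begin{thm}[{\cite[Theorem 1.7 and the paragraph after it]{OS2}}]\label{T:OS}
Every separable superreflexive space embeds into a Banach space $V$ with
an FDD for which there are $1<q<\infty$ and $c<\infty$ such that
$\|\sum v_k\|\le c(\sum\|v_k\|^q)^{1/q}$ for every finite block sequence
$(v_k)$.
\end{thm}

The space $V$ need not be superreflexive. We keep only the vectors of $V$
which can be built from $X$ and from block projections of $X$.

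\begin{prop}\label{P:FDD}
If $X$ is separable and superreflexive, then for some $1<q<\infty$ it
embeds into a quotient of $\ell_q(X)$ which has an FDD.
\end{prop}

\begin{proof}
Let $X\subseteq V$ and $q$ be as in Theorem \ref{T:OS}, and let $(Q_n)$
be the partial sum projections of the FDD. Put $X_m=X\cap Q_m(V)$. As in
\cite{OS1}, we may assume that $\bigcup_mX_m$ is dense in $X$. Indeed,
take a biorthogonal system $(u_j,u_j^*)$ in $X\times V^*$ such that
$(u_j)$ spans a dense subspace of $X$, and finitely supported vectors
$u_j'$ with $\sum\|u_j^*\|\,\|u_j'-u_j\|<1$. Then
$v\mapsto v+\sum u_j^*(v)(u_j'-u_j)$ is an automorphism of $V$ which
sends $u_j$ to $u_j'$, and we replace $X$ by its image.

We claim that for each $n$ there is $m>n$ such that
\begin{equation}\label{E:lift}
\text{for each }x\in X\text{ there is }x'\in X_m\text{ with }
Q_nx'=Q_nx\text{ and }\|x'\|\le2\|x\|.
\end{equation}
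Give the finite dimensional space $E=Q_n(X)$ the quotient norm induced by
$Q_n|_X$. The sets $Q_n(B_{X_m})$ increase with $m$, and their union is
dense in the compact set $B_E$. Hence
$B_E\subseteq Q_n(B_{X_m})+\frac12B_E$ for some $m>n$. Iterating this
inclusion gives $B_E\subseteq2Q_n(B_{X_m})$, which implies
\eqref{E:lift}.

Choose $0=m_0<m_1<\cdots$ so that \eqref{E:lift} holds with $n=m_k$ and
$m=m_{k+1}$ for all $k\ge1$. Let $D_k=Q_{m_k}-Q_{m_{k-1}}$, where
$Q_0=0$. By the upper estimate in Theorem \ref{T:OS}, the operator
\[
\Phi:X\oplus_q\ell_q(X)\to V,\qquad
\Phi\big(x,(y_j)\big)=x+\sum_{j=1}^\infty D_jy_j,
\]
is well defined and bounded. Let $\hat X$ be its range with the quotient
norm. Then $\hat X$ is a Banach space and a quotient of $\ell_q(X)$. For
$x\in X$ we have $\|\Phi\|^{-1}\|x\|\le\|x\|_{\hat X}\le\|x\|$, so $X$
embeds into $\hat X$.

Given $k\ge1$ and $x\in X$, take $x'\in X_{m_{k+1}}$ as in
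\eqref{E:lift}. Then $Q_{m_k}x=Q_{m_k}x'=x'-D_{k+1}x'$, and so
\[
Q_{m_k}\Phi\big(x,(y_j)\big)=\Phi\big(x',(y_1,\dots,y_k,-x',0,0,\dots)\big).
\]
Thus $Q_{m_k}$ restricts to a finite rank projection on $\hat X$ of norm
at most $4$. The vectors $\Phi(x,(y_j))$ with $x\in\bigcup_mX_m$ and only
finitely many $y_j\ne0$ are dense in $\hat X$, and each of them is fixed
by $Q_{m_k}$ for all large $k$. Hence $Q_{m_k}\to\Id$ pointwise on
$\hat X$. As $Q_{m_j}Q_{m_k}=Q_{m_{\min(j,k)}}$, these projections
determine an FDD of $\hat X$.
\end{proof}

Theorem \ref{T:super} now follows by combining Theorem \ref{T:rep} with
Proposition \ref{P:FDD}.

\begin{proof}[Proof of Theorem \ref{T:super}]
(a) A space with a Schauder frame has the approximation property.
Conversely, suppose that $X$ has the approximation property. As $X$ is
separable and reflexive, $X^*$ is separable and has the metric
approximation property, by Grothendieck's theorems
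\cite[Section 1.e]{LT}. A space whose dual is separable and has the
bounded approximation property is isomorphic to a complemented subspace
of a space with a shrinking basis (\cite{JRZ}; see also \cite{BF}). If
$(w_i)$ is such a basis and $Q$ is a projection onto $X$, then
$(Qw_i,w_i^*|_X)_{i=1}^\infty$ is a shrinking Schauder frame for $X$. By
Theorem \ref{T:rep}, some repetition of it has an associated space $Z$
which embeds into $\ell_2(X)$. Thus $Z$ is a superreflexive space with a
basis, and $Z\cong X\oplus\ker S$.

(b) By Proposition \ref{P:FDD}, $X$ embeds into a superreflexive space
$\hat X$ with an FDD. The space $\hat X$ is separable and has the
approximation property, so by (a) it embeds into a superreflexive space
with a basis.
\end{proof}

\end{document}
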